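\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\dH}{\dim_{\mathrm H}}
\newcommand{\spt}{\operatorname{spt}}

\title{Improved dimension bounds for pinned distance sets in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E\subset\R^2$ be analytic, with $t=\dH E$. For $t\ge1$ we prove that
\[
\dH\Delta_xE\ge\frac{86-25\mathrm e}{100-29\mathrm e}=0.8522\ldots
\]
for all pins $x$ outside a set of dimension at most one. The previous
constant was $0.7813\ldots$. If $t>1.1931$, then some $x\in E$ has a pinned
distance set of full dimension, which was known for $t>\frac54$. For $t\le1$
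we raise the bound $\frac34t$ to $c(t)t$, where $c$ decreases from
$0.8641\ldots$ to $0.8069\ldots$.

The proof samples several source points on one circle and estimates the
information that two of them carry about its center. The inputs are theorems
of Ren--Wang, Katz--Tardos and Orponen--Shmerkin--Wang. The full pinned
Falconer conjecture is not proved here.
\end{abstract}

\maketitle

\section{Introduction}

Falconer's problem asks how many distances a set of given dimension must
determine. For $E\subset\R^2$ and $x\in\R^2$ write
\[
\Delta E=\{|y-z|:y,z\in E\},\qquad \Delta_xE=\{|x-y|:y\in E\}.
\]
As in \cite{IY}, the point $x$ is the \emph{pin} and the points of $E$ are
\emph{sources}. Falconer \cite{F} conjectured that $\Delta E$ has positive
length when $\dH E>1$, and this was recently proved by OpenAI \cite{OAI}; see
also \cite{BIY,ILLLR}. That theorem does not produce many distances from a
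single point. The pinned conjecture asserts that $\Delta_xE$ has positive
length for some $x\in E$, and even its weaker form $\dH\Delta_xE=1$ is open.
For $\dH E$ just above one, the best bound has been
$\dH\Delta_xE\ge0.7813\ldots$, due to Iosevich and Yavicoli
\cite[Theorem~1.1]{IY}. We improve it. Throughout,
\[
\alpha=\frac{10-3\mathrm e}{24-7\mathrm e}=0.371107\ldots
\]
is the Katz--Tardos exponent, and
\[
Q(t,p)=\min\Bigl\{1,\ \frac{(3-2\alpha)t+p+\alpha}{5-2\alpha}\Bigr\}.
\]

\begin{theorem}[Pinned distances and exceptional sets]\label{thm:main}
Let $E\subset\R^2$ be analytic with $t=\dH E\ge1$, and let $1\le p\le2$. Then
\[
\dH\{x\in\R^2:\dH\Delta_xE<Q(t,p)\}\le p.
\]
In particular, outside a set of pins of dimension at most one,
\[
\dH\Delta_xE\ge Q(1,1)=\frac{86-25\mathrm e}{100-29\mathrm e}=0.85229\ldots.
\]
\end{theorem}

For pins in $E$ the two dimension parameters can be taken equal.

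\begin{theorem}[Pins in the set]\label{thm:inside}
Let $E\subset\R^2$ be analytic with $t=\dH E\ge1$. Then
$\sup_{x\in E}\dH\Delta_xE\ge Q(t,t)$. If
\[
t>t_*=\frac{5-3\alpha}{4-2\alpha}=1.19304\ldots,
\]
then $\dH\Delta_xE=1$ for all $x$ outside a set of dimension at most $t_*$,
and hence for some $x\in E$.
\end{theorem}

Part of the argument also works below dimension one.

\begin{theorem}[Dimension at most one]\label{thm:low}
Let $E\subset\R^2$ be analytic with $0<t=\dH E\le1$. Then
\[
\sup_{x\in E}\dH\Delta_xE\ge c(t)\,t,\qquad
c(t)=\frac{4-(1+\alpha)t}{5-\alpha-(1+\alpha)t}.
\]
\end{theorem}

The function $c$ decreases from $c(0)=0.8641\ldots$ to $c(1)=0.8069\ldots$.
Its value at zero is the exponent of Katz and Tardos for finite sets
\cite{KT}. Table~\ref{tab} compares these theorems with earlier work.

\begin{table}[ht]
\centering
\caption{Comparison with earlier bounds, where $t=\dH E$.}\label{tab}
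\begin{tabular}{@{}llll@{}}
\toprule
Pins & Quantity & Earlier & Here\\
\midrule
Outside dimension one & Bound for all $t>1$ & $0.7813$ \cite{IY} & $0.8522$\\
Outside dimension one & Bound at $t=1.18$ & $0.8569$ \cite{IY} & $0.9477$\\
Outside dimension one & Full dimension & $t\ge\frac43$ \cite{Liu} & $t\ge1.2786$\\
In $E$ & Full dimension & $t>\frac54$ \cite{GIOW} & $t>1.1931$\\
In $E$ & Supremum at $t=1$ & $\frac34$ \cite{CC} & $0.8522$\\
In $E$ & Supremum for $t<1$ & $\frac34t$ \cite{CC} & $0.8069\,t$\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Earlier work and borrowed ideas}

For $t$ slightly above one, and outside a set of pins of dimension one,
Keleti--Shmerkin proved the bound $\frac23t$ \cite{KS}, Liu proved
$t-\frac13$ \cite{Liu}, and Stull proved $\frac12+\frac t4$ \cite{S}.
Fiedler--Stull \cite{FS} refined Stull's method. Guth, Iosevich, Ou and Wang
\cite{GIOW} obtained positive length for $t>\frac54$; a second proof is in
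\cite{GLW}. Optimal conclusions are known for special sets or special pin
measures; see \cite{SW,Liu26} and \cite[\S1.4.2]{CSWZ}. For finite sets,
OpenAI \cite{OAIpin} showed that most of $m$ points determine $m^{1-o(1)}$
distinct distances. We use neither \cite{OAI} nor \cite{OAIpin}.

The closest predecessor is \cite{IY}. The plan of passing from rich circles
to rich bisectors, whose directions are sums of angles, goes back to
Solymosi--T\'oth \cite{ST} and Katz--Tardos \cite{KT}. Iosevich and Yavicoli
brought it to the fractal problem and combined it with the Furstenberg
estimate of Ren--Wang \cite{RW}, and we take that combination from them.
Reading a bisector as a projection of the pin is Stull's idea \cite{S}.
Linearizing the distance on blocks of scales, and cutting a profile along its
convex minorant, are standard; see \cite{KS,SW,OS}. Our bookkeeping of
entropies resembles Hrushovski's coarse dimension \cite{H}.

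The new steps are Propositions~\ref{prop:bisector} and~\ref{prop:flat}. The
first replaces the circle drawings and tube counts of \cite{IY} by one
information inequality. The second is a local sum-product statement in the
spirit of \cite{OS}. It is an entropy counterpart of the dependence on the
pin profile in Liu's $L^2$ estimates \cite{Liu26}.

\subsection{Outline of the proofs}

Take an independent random pin $x$ and source $y$, and suppose that $|x-y|$
has little entropy at resolution $\delta^n$. Then the circle about $x$
through $y$ carries many sources. Suppose they branch at scale $\delta^b$,
and sample two of them at this separation. The pin lies near their
perpendicular bisector. The information they give about $x$ is at most the
entropy of the distance within a $\delta^b$-square of sources. It is also
bounded below by the Furstenberg estimate, because Katz--Tardos shows that
the bisector has many possible directions. This comparison yields
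Theorem~\ref{thm:low}.

For the stronger bounds we examine a scale $n$ at which the distance entropy
grows at rate less than one. Branching of the circle at scale $b$ then forces
the pins to branch slowly at scale $n-b$. Since the pins have dimension at
least one, they must have excess entropy at coarser scales, and this excess
strengthens the Furstenberg estimate.

Sections~\ref{sec:prelim} and~\ref{sec:inputs} set up the language and the
inputs. Sections~\ref{sec:bisector} and~\ref{sec:flat} prove the two new
steps, Sections~\ref{sec:high} and~\ref{sec:low} carry out the calculations,
and Section~\ref{sec:sets} returns to sets.

\section{Preliminaries}\label{sec:prelim}

\subsection{Entropy at finite precision}

The integer $N$ tends to infinity along some sequence, and $\delta=2^{-N}$. A
random variable means a sequence of random variables, one for each $N$, with
at most $\delta^{-C}$ values for some fixed $C$. For a bounded random vector
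$z$, let $z_u$ be the dyadic cube of side $2^{-\lfloor uN\rfloor}$ containing
$z$. We call it $z$ \emph{at precision} $u$.

A variable $Z$ is \emph{uniform}, with entropy $H(Z)=h$, if it takes at most
$\delta^{-h-o(1)}$ values and each has probability at most $\delta^{h-o(1)}$.
With probability $1-o(1)$ it then takes a \emph{typical} value, meaning one
of probability $\delta^{h+o(1)}$. Its Shannon entropy in bits is $(h+o(1))N$.
A \emph{refinement} consists of passing to a subsequence and conditioning on
events of probability $\delta^{o(1)}$. It preserves uniformity and the value
of $H$.

\begin{lemma}[Uniformization and copies]\label{lem:copies}
\leavevmode
\begin{enumerate}
\item[(a)] Any countable family of random variables can be made uniform by a
refinement.
\item[(b)] Suppose $W$ and $(W,y)$ are uniform, and let $y^1,\dots,y^k$ be
conditionally independent copies of $y$ given $W$. After a refinement,
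\[
H(W,y^1,\dots,y^k)=H(W)+k\bigl(H(W,y)-H(W)\bigr).
\]
Every uniform function of $(W,y)$ has the same entropy when evaluated at
$(W,y^i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For one variable, discard the values of probability less than $\delta^{C+1}$
and sort the others into $O(N)$ dyadic classes by probability. Condition on
the most likely class, and pass to a subsequence on which the normalized
logarithm of its size converges. A diagonal argument gives (a).

In (b), discard the atypical values of $W$. Each value of the tuple then has
probability at most $\delta^{h-o(1)}$, where $h$ is the asserted entropy.
This persists under further refinement and gives the lower bound.
Submodularity of Shannon entropy gives the upper bound. The last assertion
holds because $(W,y^i)$ had the law of $(W,y)$ before the refinement.
\end{proof}

Whenever we introduce new variables, we refine so that all finite tuples of
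them and the old ones, at rational precisions, are uniform. Earlier entropies
do not change. The tuples are then uniform at all real precisions, and their
entropies are Lipschitz in the precisions. Conditional entropy
$H(\cdot\mid\cdot)$ and mutual information $I(\cdot\,;\cdot\mid\cdot)$ are
defined by the usual formulas and obey the Shannon inequalities. We say that
$W$ \emph{determines} $Z$ if each value of $W$ leaves $\delta^{-o(1)}$
possibilities for $Z$. In that case $H(Z\mid W)=0$.

\subsection{Pairs and their profiles}

A \emph{pair} consists of random points $x,y\in\delta\mathbb Z^2$ with
\[
|x|\le\tfrac15,\qquad |y-(1,0)|\le\tfrac15,\qquad I(x;y)=0.
\]
Let $(r,\theta)$ be the polar coordinates of $y-x$. Given $x$, the variables
$y_u$ and $(r_u,\theta_u)$ determine each other. For $0\le u\le1$ define the
profiles
\[
f(u)=H(y_u),\quad g(u)=H(x_u),\quad d(u)=H(r_u\mid x),\quad
\Theta(u)=H(\theta_u\mid x).
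\]
They are nondecreasing and vanish at zero. The first two are $2$-Lipschitz
and the last two are $1$-Lipschitz. For $0\le b\le n\le1$ put
\[
D(b,n)=H(r_n\mid x,y_b).
\]
Then $D(b,b)=0$, and for $b\le m\le n$,
\begin{equation}\label{eq:increment}
D(b,n)-D(b,m)=H(r_n\mid x,y_b,r_m)\le d(n)-d(m).
\end{equation}

When $n$ is fixed, the \emph{circle profile} is
\[
\rho(b)=H(y_b\mid x,r_n)=H(\theta_b\mid x,r_n),\qquad 0\le b\le n.
\]
It is nondecreasing and $1$-Lipschitz, with $0\le\rho\le\Theta$. Expanding
$H(y_b,r_n\mid x)$ in two ways, and using \eqref{eq:increment} with $m=b$,
gives
\begin{equation}\label{eq:chain}
d(n)=f(b)-\rho(b)+D(b,n),\qquad f(b)-\rho(b)\ge d(b).
\end{equation}

Call $b\in(0,n)$ a \emph{branching scale} if $\rho(u)>\rho(b)$ for all
$u\in(b,n]$. Every interval on which $\rho$ is not constant contains one,
namely the last point where $\rho$ takes a given intermediate value. Put
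\[
R=\rho(n)=f(n)-d(n),\qquad B=\min\{b:\rho(b)=R\},\qquad J=f(B)-R.
\]
Then $B\ge R$. If $R>0$, then $B$ is a limit of branching scales. By
\eqref{eq:chain},
\begin{equation}\label{eq:last}
d(n)=J+D(B,n),\qquad J\ge d(B).
\end{equation}

Finally, let $x,\bar x$ lie in the pin disc and $y,\bar y$ in the source
disc, and let $e$ be a unit normal to $\bar y-\bar x$. Integrating the mixed
second derivative of the distance gives
\begin{multline}\label{eq:taylor}
|x-y|-|x-\bar y|-|\bar x-y|+|\bar x-\bar y|\\
=-\frac{((x-\bar x)\cdot e)((y-\bar y)\cdot e)}{|\bar x-\bar y|}
+O\bigl(|x-\bar x|\,|y-\bar y|\,(|x-\bar x|+|y-\bar y|)\bigr).
\end{multline}
In particular the left side is $O(|x-\bar x|\,|y-\bar y|)$. In each dyadic
square meeting one of the two discs we fix a \emph{marked point} belonging to
that disc.

\section{The incidence and sum estimates in entropy form}\label{sec:inputs}

\subsection{The Furstenberg estimate}

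For $0<\sigma\le1$ and $0<\tau\le2$ put
\[
F(\sigma,\tau)=\min\Bigl\{\tau,\frac{\sigma+\tau}2,1\Bigr\}.
\]
A family of dyadic $\Delta$-squares is a $(\Delta,\tau,C)$-set if each ball
of radius $\varrho\ge\Delta$ meets at most a proportion $C\varrho^\tau$ of
them. A dyadic $\Delta$-tube is the union of the lines whose slope and
intercept lie in a given dyadic $\Delta$-square of $[-1,1)^2$. Families of
tubes are identified with families of these squares.

\begin{theorem}[Ren--Wang {\cite[Theorem~4.1]{RW}}]\label{thm:RW}
Given $\sigma,\tau$ and $\epsilon>0$, there is $\epsilon_0>0$ such that the
following holds for small $\Delta$. Let $\mathcal P$ be a nonempty
$(\Delta,\tau,\Delta^{-\epsilon_0})$-set in $[0,1)^2$. For each
$P\in\mathcal P$ let $\mathcal T(P)$ be a
$(\Delta,\sigma,\Delta^{-\epsilon_0})$-set of between $M$ and $2M$ tubes
meeting $P$. Then
$\#\bigcup_P\mathcal T(P)\ge\Delta^{-F(\sigma,\tau)+\epsilon}M$.
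\end{theorem}

\begin{lemma}\label{lem:RW}
Given $\sigma,\tau$ and $\epsilon>0$, there is $\epsilon'>0$ with the
following property. Let $0<\lambda\le1$, let $X$ be a bounded random point,
and let $\ell$ be a random line through $X$ with direction $\omega$. Suppose
that $(W,Z)$ determines $\ell$ at precision $\lambda$, and that for
$0\le u\le\lambda$,
\[
H(X_u\mid W)\ge\tau u-\epsilon'\lambda,\qquad
H(\omega_u\mid X_\lambda,W)\ge\sigma u-\epsilon'\lambda.
\]
Then $I(X_\lambda;Z\mid W)\ge(F(\sigma,\tau)-\epsilon)\lambda$.
\end{lemma}

\begin{proof}
After a refinement and a fixed similarity, $X\in[0,\frac12)^2$ and $\ell$ has
slope in $[-\frac12,\frac12]$. Put $\Delta=2^{-\lfloor\lambda N\rfloor}$ and
$\epsilon'=\epsilon_0/5$, and let $T$ be the dyadic $\Delta$-tube of $\ell$.
Take a finite grid of precisions $u\in[0,\lambda]$ of mesh at most
$\epsilon'\lambda$, containing both endpoints. Call an outcome good if
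\[
W,\quad (W,X_u),\quad (W,X_\lambda,\omega_u),\quad (W,X_\lambda,T),\quad (W,T)
\]
are all typical for $u$ in the grid. Fix a value $w$ of $W$ given which good
outcomes have probability at least $\frac34$. Let $\mathcal P$ consist of the
values $P$ of $X_\lambda$ for which good outcomes have probability at least
$\frac12$ given $(w,P)$. Let $\mathcal T(P)$ be the set of tubes in these
outcomes.

Given $w$, the family $\mathcal P$ has probability at least $\frac12$. Each
member has probability $\delta^{H(X_\lambda\mid W)+o(1)}$, and its ancestor
at a grid precision $u$ has probability $\delta^{H(X_u\mid W)+o(1)}$. Hence
$\mathcal P$ is a $(\Delta,\tau,\Delta^{-4\epsilon'})$-set. In the same way
each $\mathcal T(P)$ is a $(\Delta,\sigma,\Delta^{-4\epsilon'})$-set, with
$\delta^{-H(T\mid X_\lambda,W)+o(1)}$ members. Pigeonholing makes these
cardinalities comparable, at a logarithmic cost. There are at most
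$\delta^{-H(T\mid W)-o(1)}$ tubes in all. Theorem~\ref{thm:RW} therefore gives
\[
H(T\mid W)-H(T\mid X_\lambda,W)\ge(F(\sigma,\tau)-\epsilon)\lambda.
\]
The left side is $I(X_\lambda;T\mid W)\le I(X_\lambda;Z\mid W)$.
\end{proof}

We will apply this on blocks of scales. Say that a function $\Pi$ is a
\emph{$\sigma$-gain for $\varphi$ on $[a,c]$} if
\[
\Pi(c')-\Pi(a')\ge(c'-a')F(\sigma,\tau)
\]
whenever $[a',c']\subset[a,c]$, $0<\tau\le2$, and
$\varphi(u)-\varphi(a')\ge\tau(u-a')$ for all $u\in[a',c']$.

\begin{lemma}[Summing over blocks]\label{lem:blocks}
Let $\Pi$ be a $\sigma$-gain for a continuous function $\varphi$ on $[a,c]$.
Suppose $0<\tau_0\le\tau_1\le2$ and
\[
\varphi(u)-\varphi(a)\ge\tau_0(u-a),\qquad
\varphi(c)-\varphi(u)\le\tau_1(c-u)\qquad(a\le u\le c).
\]
If $k_1\ge0$ and $k_0+k_1\tau\le F(\sigma,\tau)$ on $[\tau_0,\tau_1]$, then
\[
\Pi(c)-\Pi(a)\ge k_0(c-a)+k_1(\varphi(c)-\varphi(a)).
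\]
\end{lemma}

\begin{proof}
The case $\tau_0=\tau_1$ is immediate. Otherwise take slopes
$\tau_0=\varsigma_0<\dots<\varsigma_j=\tau_1$ with gaps at most $\epsilon$.
Let $a_i$ minimize $\varphi(u)-\varsigma_iu$ on $[a,c]$. We may take $a_0=a$
and $a_j=c$, and the $a_i$ are nondecreasing. On $[a_i,a_{i+1}]$ the
definition applies with $\tau=\varsigma_i$, while
$\varphi(a_{i+1})-\varphi(a_i)\le(\varsigma_i+\epsilon)(a_{i+1}-a_i)$. Sum
over $i$ and let $\epsilon\to0$.
\end{proof}

\subsection{Sums within rows}

\begin{theorem}[Katz--Tardos {\cite[Corollary~5]{KT}}]\label{thm:KT}
For each $\epsilon>0$ there is an integer $k$ such that, in every real
$m\times k$ matrix with pairwise distinct entries, the sums of two entries
from a common row take at least $m^{\alpha-\epsilon}$ values.
\end{theorem}

\begin{lemma}\label{lem:KT}
Let $\epsilon<\alpha$ and $k$ be as above. Let $\xi^1,\dots,\xi^k$ be random
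integers that are always pairwise distinct, with $H(\xi^i\mid V)\ge h$ for
all $i$. Then
\[
\max_{i<j}H(\xi^i+\xi^j\mid V)\ge(\alpha-\epsilon)h.
\]
\end{lemma}

\begin{proof}
Call the maximum $h'$. Fix a typical value of $V$ given which, with
probability at least $\frac12$, all the variables $(V,\xi^i)$ and
$(V,\xi^i+\xi^j)$ are typical. Among the rows $(\xi^1,\dots,\xi^k)$ occurring
in this event, choose a maximal family with all entries distinct, say of size
$m$. Every row in the event shares an entry with the family, so
$\frac12\le k^2m\,\delta^{h-o(1)}$. The family has at most
$\delta^{-h'-o(1)}$ sums. Now apply Theorem~\ref{thm:KT}.
\end{proof}

\section{The bisector inequality}\label{sec:bisector}

Each branching scale of the circle allows projection information about the
pin to be transferred to the distance.

\begin{proposition}\label{prop:bisector}
Let $b$ be a branching scale for $n$, and put
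\[
L=n-b,\qquad S(u)=(1-\alpha)\Theta(\min\{u,b\})+\alpha\Theta(u).
\]
There is a function $\Pi$ on $[0,L]$, with $\Pi(0)=0$, such that:
\begin{enumerate}
\item[(a)] $\Pi(L)-\Pi(a)\le D(b,n)-D(b,a+b)$ for $0\le a\le L$;
\item[(b)] if $[a,c]\subset[0,L]$, $\sigma>0$, and $S(u)\ge\sigma u$ for
$0\le u\le c-a$, then $\Pi$ is a $\sigma$-gain for $g$ on $[a,c]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a small $\epsilon>0$ and take $k$ from Theorem~\ref{thm:KT}. Put
$W=(x,r_n,y_b)$, and take a large fixed number of copies $y^i$ of $y$ given
$W$, as in Lemma~\ref{lem:copies}. Let $\theta^i$ be the angle of $y^i-x$.

\emph{The copies are separated.} Refine so that each $|y^i-y^j|$ stays in one
dyadic range, and so that its exponent converges. The copies share the square
$y_b$, so $|y^i-y^j|=O(\delta^b)$. For $b<u\le n$, conditional independence
gives
\[
H(y^j_u\mid W,y^i)=H(y_u\mid W)=\rho(u)-\rho(b)>0.
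\]
Thus $y^i$ does not determine $y^j_u$, and $|y^i-y^j|=\delta^{b+o(1)}$. The
two radii agree to $O(\delta^n)$, so also
$|\theta^i-\theta^j|=\delta^{b+o(1)}$.

\emph{Some pair has many bisector directions.} Put
$\omega^{ij}=\frac12(\theta^i+\theta^j)$. The functions
$u\mapsto H(\omega^{ij}_u\mid x)$ are $1$-Lipschitz and vanish at zero. They
can therefore be given colors, in a number depending only on $\epsilon$, so
that functions of one color differ by at most $\epsilon$. By Ramsey's theorem
we may assume that all pairs among $y^1,\dots,y^k$ have the same color.

For $u\le b$, the variables $\omega^{ij}_u$ and $\theta^1_u$ determine each
other, so $H(\omega^{ij}_u\mid x)=\Theta(u)=S(u)$. For $b<u\le L$, the
integers $\xi^i=\lfloor2^{\lfloor uN\rfloor}\theta^i\rfloor$ are pairwise
distinct for large $N$. Each has entropy $\Theta(u)-\Theta(b)$ given
$V=(x,\theta^1_b)$. By Lemma~\ref{lem:KT}, some pair satisfies
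\[
H(\omega^{ij}_u\mid x)=\Theta(b)+H(\omega^{ij}_u\mid V)
\ge\Theta(b)+(\alpha-\epsilon)(\Theta(u)-\Theta(b))\ge S(u)-\epsilon.
\]
Since all pairs have one color, $\omega=\omega^{12}$ satisfies
\begin{equation}\label{eq:directions}
H(\omega_u\mid x)\ge S(u)-2\epsilon\qquad(0\le u\le L).
\end{equation}

Define $\Pi_\epsilon(u)=I(x_u;y^1,y^2)$, so that
\[
\Pi_\epsilon(c)-\Pi_\epsilon(a)=I(x_c;y^1,y^2\mid x_a).
\]
These functions are $2$-Lipschitz. Let $\Pi$ be a uniform limit of them along
a sequence $\epsilon\to0$.

\emph{Proof of (b).} Let $\ell$ be the line through $x$ with direction
$\omega$. Moving $y^2$ radially by $O(\delta^n)$ makes $\ell$ exactly the
perpendicular bisector of $y^1$ and $y^2$. These points are
$\delta^{b+o(1)}$ apart, so $(y^1,y^2)$ determines $\ell$ at precision $L$.
For $[a',c']\subset[a,c]$, rescale the square $x_{a'}$ to unit size. Apply
Lemma~\ref{lem:RW} to the images of $x$ and $\ell$, conditioning on $x_{a'}$,
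with $Z=(y^1,y^2)$ and $\lambda=c'-a'$. The point has profile
$g(a'+u)-g(a')$, and \eqref{eq:directions} is the hypothesis on directions.
Letting $\epsilon\to0$ gives (b).

\emph{Proof of (a).} Since $I(x;y^1)=0$,
\begin{equation}\label{eq:twoterms}
\Pi_\epsilon(L)-\Pi_\epsilon(a)\le I(x;y^1,y^2\mid x_a)
=H(y^2\mid y^1,x_a)-H(y^2\mid y^1,x).
\end{equation}
The variable $W$ is a function of $(x,y^1)$, so
\[
H(y^2\mid y^1,x)=H(y\mid W)=H(y\mid y_b)-D(b,n).
\]
Let $\bar x$ be the marked point of $x_a$, and let $U$ be $|\bar x-y^2|$ at
precision $a+b$. By \eqref{eq:taylor},
\[
|\bar x-y^2|-|\bar x-y^1|=O(\delta^n+\delta^{a+b})=O(\delta^{a+b}).
\]
Hence $(y^1,x_a)$ determines $U$. Next use \eqref{eq:taylor} with $\bar y$
the marked point of $y_b$. It shows that, given $(x,y_b)$, the variables $U$
and $r_{a+b}$ determine each other. Therefore
\[
H(U\mid y_b,x_a)\ge H(U\mid y_b,x)=D(b,a+b).
\]
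As $U$ is a function of $(y^2,x_a)$, we obtain
\[
H(y^2\mid y^1,x_a)\le H(y^2\mid y_b,x_a,U)\le H(y\mid y_b)-D(b,a+b).
\]
Substitution in \eqref{eq:twoterms} proves (a).
\end{proof}

\section{Branching circles force slowly branching pins}\label{sec:flat}

Over a short block of scales, pins together with their radii behave like
points of a plane, and sources behave like lines. A second application of the
Furstenberg estimate results.

\begin{proposition}\label{prop:flat}
Suppose $\Theta(u)=u$ for all $u$. Let $0<b<n<1$, and suppose that the
derivatives $g'(n-b)$, $\rho'(b)$ and $\beta=\partial_nD(b,n)$ exist. If
$\beta<1$ and $\rho'(b)>0$, then
\[
g'(n-b)+\rho'(b)\le1.
\]
\end{proposition}

\begin{proof}
Since $\rho'(b)\le1$, we may assume that $\gamma=\min\{1,g'(n-b)\}$ is
positive. Fix $0<\lambda<\min\{b,\frac12(n-b)\}$ and put $a=n-b-\lambda$.
Errors $o(\lambda)$ below refer to the limit $\lambda\to0$, taken after
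$N\to\infty$, and are uniform in $0\le u\le\lambda$.

Let $\bar x,\bar y$ be the marked points of $x_a,y_b$, and let $e$ be a unit
normal to $\bar y-\bar x$. Put
\[
\xi=(x-\bar x)\cdot e,\qquad
\zeta=-\frac{(y-\bar y)\cdot e}{|\bar x-\bar y|},\qquad
\chi=|\bar x-y|-|\bar x-\bar y|.
\]
Then $\xi=O(\delta^a)$ and $\zeta=O(\delta^b)$. Since $\lambda<a$ and
$\lambda<b$, \eqref{eq:taylor} gives
\begin{equation}\label{eq:linear}
r-|x-\bar y|=\chi+\xi\zeta+O(\delta^n).
\end{equation}
Let $\bar\chi$ be the left endpoint of $\chi_{a+b}$, and set
\[
W=(x_a,y_b,\bar\chi),\qquad
X=\bigl(\delta^{-a}\xi,\ \delta^{-a-b}(\chi-\bar\chi+\xi\zeta)\bigr).
\]
The bounded point $X$ lies on the line $\ell$ with slope $\delta^{-b}\zeta$
and intercept $\delta^{-a-b}(\chi-\bar\chi)$. This line is a function of
$(y,W)$. Also $W$ is a function of $(x_a,y)$, so $I(x;y\mid x_a)=0$ implies
\begin{equation}\label{eq:indep}
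I(x;y\mid W)=I(x;W\mid x_a)=0.
\end{equation}

\emph{The information in the line.} By \eqref{eq:linear}, given $(x,y_b)$ the
variables $\bar\chi$ and $r_{a+b}$ determine each other. Given $(x,W)$, so do
$X_u$ and $r_{a+b+u}$. As $a+b=n-\lambda$,
\begin{equation}\label{eq:vertical}
H(X_u\mid x,W)=D(b,a+b+u)-D(b,a+b)=\beta u+o(\lambda).
\end{equation}
Together with \eqref{eq:indep}, this yields
\begin{equation}\label{eq:upper}
I(X_\lambda;y\mid W)\le I(x;y\mid W)+H(X_\lambda\mid x,W)
=\beta\lambda+o(\lambda).
\end{equation}

\emph{The entropy of the point.} We claim that
$H(\xi_{a+u}\mid W)\ge\gamma u-o(\lambda)$. It suffices to treat
$u\ge\epsilon\lambda$ for each fixed $\epsilon>0$. Consider the point
$\delta^{-a}(x-\bar x)$ and the line through it parallel to $\bar y-\bar x$.
The line is determined at precision $u$ by $Z=(W,\xi_{a+u})$. Its direction
is $\theta+O(\delta^\lambda)$, so it has entropy $v$ at precision $v\le u$,
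even given $x$. Given $x_a$, the point has entropy
$g(a+v)-g(a)\ge\gamma v-o(\lambda)$ at precision $v$. Lemma~\ref{lem:RW},
with $\sigma=1$ and $\tau=\gamma$, gives
$I(x;Z\mid x_a)\ge\gamma u-o(\lambda)$. By \eqref{eq:indep} the left side is
at most $H(\xi_{a+u}\mid W)$, which proves the claim. Since $\xi$ is a
function of $(x,W)$, the claim and \eqref{eq:vertical} imply
\[
H(X_u\mid W)\ge H(\xi_{a+u}\mid W)+H(X_u\mid x,W)
\ge(\gamma+\beta)u-o(\lambda).
\]

\emph{The entropy of the direction.} The triple $(x,r_n,y_b)$ determines
$(X_\lambda,W)$. For fixed $x$, the functions $r$ and $\zeta$ are
bi-Lipschitz coordinates on the square $y_b$, because their gradients are
almost orthogonal. So the triple and the slope of $\ell$ at precision $u$
determine $y_{b+u}$. Given $(X_\lambda,W)$, that slope therefore has entropy
at least
\[
H(y_{b+u}\mid x,r_n,y_b)=\rho(b+u)-\rho(b)=\rho'(b)u+o(\lambda).
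\]

Apply Lemma~\ref{lem:RW} to $X$ and $\ell$ with $Z=y$. Comparing with
\eqref{eq:upper} and letting $\lambda\to0$, we find
\[
\beta\ge\min\Bigl\{\gamma+\beta,\ \frac{\rho'(b)+\gamma+\beta}2,\ 1\Bigr\}.
\]
The first and third entries exceed $\beta$. Hence
$\gamma+\rho'(b)\le\beta<1$, and in particular $\gamma=g'(n-b)$.
\end{proof}

\section{The profile bound in dimension at least one}\label{sec:high}

\begin{proposition}\label{prop:high}
Let $1\le t,p\le2$. If a pair satisfies $f(u)\ge tu$, $g(u)\ge pu$ and
$\Theta(u)=u$ on $[0,1]$, then $d(1)\ge Q(t,p)$.
\end{proposition}

Since $Q(t,\frac53)=1$, we may assume that $\kappa=p-1\le\frac23$. Write
\[
\phi(u)=u-d(u),\qquad h(u)=g(u)-u\ge\kappa u.
\]
The deficit $\phi$ is nondecreasing, and the excess $h$ is $1$-Lipschitz.
Call $n\in(0,1)$ \emph{critical} if $\phi'(n)$ exists and is positive, and
$\partial_nD(b,n)$ exists for almost every $b\in(0,n)$. By the theorems of
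Rademacher and Fubini, $\phi'=0$ almost everywhere off the critical set. At a
critical scale,
\begin{equation}\label{eq:strict}
d(n)-d(m)<n-m\qquad(0\le m<n),
\end{equation}
and $R=\phi(n)+f(n)-n>0$. Also $\partial_nD(b,n)\le d'(n)<1$ by
\eqref{eq:increment}. In the next two lemmas $n$ is critical.

\begin{lemma}[The gain from the pin excess]\label{lem:gain}
Let $b$ be a branching scale and $L=n-b$. Then $b<n/2$, we have $h(u)>h(L)$
for $L-b\le u<L$, and
\begin{equation}\label{eq:gain}
2D(b,n)\ge n+h(n-b)+\alpha(n-2b).
\end{equation}
\end{lemma}

\begin{proof}
Take $\Pi$ from Proposition~\ref{prop:bisector}. Here
$S(u)=\min\{u,b+\alpha(u-b)\}$. Part (a), \eqref{eq:increment} and
\eqref{eq:strict} give
\begin{equation}\label{eq:deficient}
\Pi(L)-\Pi(a)<L-a\qquad(0\le a<L).
\end{equation}
Suppose $h(u)\le h(L)$ for some $u$ with $\max\{0,L-b\}\le u<L$. Then $h$
attains its minimum over $[u,L]$ at some $a<L$. Part (b) on $[a,L]$, with
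$\sigma=\tau=1$, contradicts \eqref{eq:deficient}. So there is no such $u$.
Because $h(0)=0\le h(L)$, it follows that $L>b$. This proves the first two
assertions.

The quotient $(g(L)-g(u))/(L-u)$ is less than one on $[L-b,L)$ and at least
one at $u=0$. It therefore attains its maximum $\tau\in[1,2]$ at some
$c<L-b$. Thus
\[
g(u)\ge g(c)+\tau(u-c)\qquad(0\le u\le L),
\]
with equality at $u=L$. Since $S$ is concave, (b) applies on $[c,L]$ with
$\sigma=\alpha+(1-\alpha)b/(L-c)$. By \eqref{eq:deficient} we have
$F(\sigma,\tau)<1$. Hence $F(\sigma,\tau)=\frac12(\sigma+\tau)$, and
$\tau<2-\alpha$. We obtain
\[
2(\Pi(L)-\Pi(c))\ge g(L)-g(c)+\alpha(L-c)+(1-\alpha)b.
\]
On $[0,c]$ the function $\Pi$ is an $\alpha$-gain for $g$, and
$F(\alpha,\tau')=\frac12(\alpha+\tau')$ for $1\le\tau'\le\tau$.
Lemma~\ref{lem:blocks} with $\tau_0=1$ and $\tau_1=\tau$ gives
$2\Pi(c)\ge g(c)+\alpha c$. Add the two estimates and use
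$\Pi(L)\le D(b,n)$.
\end{proof}

\begin{lemma}[The size of the pin excess]\label{lem:height}
We have $h(n-B)\ge\kappa n+R-\frac78(B-R)$.
\end{lemma}

\begin{proof}
We must show that $\Psi(B)\ge0$, where $\Psi$ is the Lipschitz function
\[
\Psi(b)=h(n-b)-\kappa n-\rho(b)+\tfrac78(b-\rho(b)).
\]
Clearly $\Psi(0)\ge0$. By Lemma~\ref{lem:gain}, if $b$ is a branching scale
or a limit of branching scales, then
\begin{equation}\label{eq:record}
h(n-u)\ge h(n-b)\qquad(b\le u\le2b).
\end{equation}

A \emph{gap} is a maximal open subinterval of $(0,B)$ on which $\rho$ is
constant. Outside the gaps, all but countably many points of $(0,B)$ are
branching scales. At almost every such point,
\[
\frac{d}{db}h(n-b)=1-g'(n-b)\ge\rho'(b).
\]
This is Proposition~\ref{prop:flat} when $\rho'(b)>0$, and it follows from
\eqref{eq:record} when $\rho'(b)=0$. As $\rho'\le1$, we have $\Psi'\ge0$
almost everywhere outside the gaps.

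Let $(a,c)$ be a gap. If $c\le9a$, then $a>0$, and $a$ is a limit of
branching scales. By \eqref{eq:record} and the Lipschitz bound,
\[
h(n-c)\ge h(n-a)-\max\{0,c-2a\}\ge h(n-a)-\tfrac78(c-a).
\]
Hence $\Psi(c)\ge\Psi(a)$. If $c>9a$, call the gap long. Then
$\rho(c)\le a<c/9$ and $h(n-c)\ge\kappa(n-c)$, so
\[
\Psi(c)\ge-\tfrac23c-\tfrac19c+\tfrac78\cdot\tfrac89c=0.
\]
Let $c_0$ be the supremum of the right endpoints of the long gaps, or zero if
there are none. Then $\Psi(c_0)\ge0$. Integrating $\Psi'$ over $[c_0,B]$
gives $\Psi(B)\ge\Psi(c_0)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:high}]
Put
\[
\eta=\frac{1-\alpha}{5-2\alpha},\qquad
\Phi(u)=\phi(u)-\eta(2u-f(u)),\qquad M=\max_{[0,1]}\Phi\ge0.
\]
Let $n$ be critical, and write $z=B-R\ge0$. By \eqref{eq:last} and
$f(B)=J+R$,
\[
B-J\le\phi(B)\le\eta(B-J+z)+M,\qquad\text{so}\qquad
B-J\le\frac{\eta z+M}{1-\eta}.
\]
By continuity, \eqref{eq:gain} holds at $b=B$. With \eqref{eq:last} it gives
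\[
2\phi(n)\le2(B-J)+(1-\alpha)(n-2B)-h(n-B).
\]
Insert the bound for $B-J$, Lemma~\ref{lem:height}, and $B=R+z$:
\[
2\phi(n)+(3-2\alpha)R\le(1-\alpha-\kappa)n+\frac{2M}{1-\eta}
+\Bigl(\frac{2\eta}{1-\eta}+\frac78-2(1-\alpha)\Bigr)z.
\]
The coefficient of $z$ is negative, since $2\eta/(1-\eta)<0.35$ and
$2(1-\alpha)>1.25$. Using $R=\phi(n)+f(n)-n$, we conclude that
\begin{equation}\label{eq:key}
(5-2\alpha)\phi(n)+(3-2\alpha)(f(n)-n)
\le(1-\alpha-\kappa)n+\frac{2M}{1-\eta}.
\end{equation}

We first use this to show that $M=0$. By definition,
\[
(5-2\alpha)\Phi(n)=(5-2\alpha)\phi(n)+(1-\alpha)(f(n)-n)-(1-\alpha)n.
\]
Since $f(n)\ge n$ and $(5-2\alpha)(1-\eta)=4-\alpha$, inequality
\eqref{eq:key} implies $\Phi(n)\le M'$ at every critical scale, where
$M'=2M/(4-\alpha)$. Off the critical set $\Phi'\le0$ almost everywhere,
because $2u-f(u)$ is nondecreasing. Thus $\max\{\Phi,M'\}$ is nonincreasing.
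It equals $M'$ at zero, so $M\le M'$, and hence $M=0$.

Now \eqref{eq:key} and $f(n)\ge tn$ give, at every critical scale,
\[
\phi(n)\le\frac{5-3\alpha-p-(3-2\alpha)t}{5-2\alpha}\,n\le1-Q(t,p).
\]
The same monotonicity argument, applied to $\phi$, gives
$\phi(1)\le1-Q(t,p)$.
\end{proof}

\section{The profile bound in dimension at most one}\label{sec:low}

\begin{proposition}\label{prop:low}
Let $0<s\le1$. If a pair has $f(u)$, $g(u)$, $\Theta(u)$ and
$H(\theta_u\mid y)$ all at least $su$ on $[0,1]$, then $d(1)\ge c(s)s$.
\end{proposition}

\begin{proof}
We begin with the usual linearization at the source. Let $a<c\le2a$. Within
the square $y_a$, the circle about $x$ through $y$ stays within
$O(\delta^{2a})$ of its tangent line at $y$. After rescaling the square,
$(x,r_c,y_a)$ thus determines this line at precision $c-a$. Apply
Lemma~\ref{lem:RW} with $W=y_a$ and $Z=(x,r_c)$, and note that
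\[
I(y_c;x,r_c\mid y_a)\le D(a,c)\le d(c)-d(a).
\]
It follows that $d$ is an $s$-gain for $f$ on $[n/2,n]$, for every $n\le1$.

In this proof we use the constants
\[
q=c(s),\quad \eta=1-q=\frac{1-\alpha}{5-\alpha-(1+\alpha)s},\quad
\gamma=\frac{1-qs}{2-s},\quad A=\frac{3-\alpha-(1+\alpha)s}2.
\]
Then $0<\gamma<1$, and direct calculation shows that
\[
k:=\frac{(q-\gamma)s}{1-\gamma}=1-\frac{\gamma}{1-\gamma}
=\frac{(1-2\eta)s}{1-\eta s}.
\]
We will need the relations
\begin{equation}\label{eq:constants}
k\ge\frac{1+\alpha}2s,\qquad A>\frac\gamma{1-\gamma},\qquad
q=\frac{1+\alpha}2+A\eta.
\end{equation}
The first is equivalent to $\eta(4-(1+\alpha)s)\le1-\alpha$, which is clear.
The second follows because $A>1-\frac{1+\alpha}2s\ge1-k$. The third restates
the definition of $\eta$.

Put $h(u)=f(u)-su\ge0$ and $\Phi(u)=qsu+\gamma h(u)-d(u)$. It suffices to
show that $M=\max\Phi$ is zero. Suppose that $M>0$, and let $n$ be the least
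point where it is attained. Then
\begin{equation}\label{eq:lowrecord}
d(n)-d(u)<qs(n-u)+\gamma(h(n)-h(u))\qquad(0\le u<n),
\end{equation}
and
\begin{equation}\label{eq:lowR}
R=f(n)-d(n)=\eta sn+(1-\gamma)h(n)+M>0.
\end{equation}

\emph{Locating the branching.} Suppose that $h$ attains its minimum over
$[n/2,n]$ at some $a<n$. The affine function $qs+\gamma(\tau-s)$ is at most
$F(s,\tau)$ at $\tau=s$ and at $\tau=2$, and hence on $[s,2]$ by concavity.
Lemma~\ref{lem:blocks} on $[a,n]$ then contradicts \eqref{eq:lowrecord}. So
$h\ge h(n)$ on $[n/2,n]$. If $b\ge n/2$ were a branching scale,
Proposition~\ref{prop:bisector} with $\sigma=\tau=s$ would give
$d(n)-d(b)\ge D(b,n)\ge s(n-b)$. This again contradicts
\eqref{eq:lowrecord}. Hence $B\le n/2$.

\emph{The bisector estimate.} Let $b$ be a branching scale. Since
$\Theta(b)\ge\rho(b)$, the hypothesis of Proposition~\ref{prop:bisector}(b)
holds on $[0,n-b]$ with
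\[
\sigma=\min\Bigl\{s,\ \alpha s+(1-\alpha)\frac{\rho(b)}{n-b}\Bigr\}.
\]
Take $\tau=s$, let $b\to B$, and write $L=n-B$. We get
\begin{equation}\label{eq:lowD}
D(B,n)\ge\min\Bigl\{sL,\ \frac{1+\alpha}2sL+\frac{1-\alpha}2R\Bigr\}.
\end{equation}
By \eqref{eq:last}, $D(B,n)=f(n)-f(B)=sL+h(n)-h(B)$. This is at most
$d(n)-d(B)$, so \eqref{eq:lowrecord} forces $h(n)<h(B)$. Thus $D(B,n)<sL$,
and the second entry in \eqref{eq:lowD} is a lower bound for $D(B,n)$.

\emph{The contradiction.} From $\Phi(B)\le M$ and \eqref{eq:last},
\[
J\ge d(B)\ge qsB+\gamma(J+R-sB)-M,\qquad\text{so}\qquad
J\ge R+k(B-R)-\frac M{1-\gamma}.
\]
Add the bound for $D(B,n)$. Using $B\ge R$ and the first relation in
\eqref{eq:constants}, we obtain
\[
qsn+\gamma h(n)-M=d(n)\ge\frac{1+\alpha}2sn+AR-\frac M{1-\gamma}.
\]
Substitute \eqref{eq:lowR}. The multiples of $sn$ cancel by the third
relation, leaving
\[
0\ge\Bigl(A-\frac\gamma{1-\gamma}\Bigr)\bigl((1-\gamma)h(n)+M\bigr).
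\]
Both factors are positive, which is the required contradiction.
\end{proof}

\section{From profiles to sets}\label{sec:sets}

A probability measure is $s$-Frostman if it gives mass $O(\varrho^s)$ to
balls of radius $\varrho$. An analytic set of dimension greater than $s$
contains the compact support of such a measure \cite[Chapter~8]{M}. For a set
$G$ of pairs $(x,y)$, write $G_x$ and $G^y$ for its sections. A
$\varrho$-tube is the $\varrho$-neighborhood of a line.

\begin{theorem}[Orponen--Shmerkin--Wang {\cite[Corollary~2.18]{OSW}}]
\label{thm:OSW}
Let $0<\sigma<s\le1$. Let $\nu,\mu$ be $s$-Frostman probability measures on
$\R^2$ with disjoint compact supports, both vanishing on lines. Then there
are $K<\infty$ and a Borel set $G\subset\spt\nu\times\spt\mu$ of positive
$\nu\times\mu$ measure such that
\[
\mu(G_x\cap T)\le K\varrho^\sigma,\qquad \nu(G^y\cap T')\le K\varrho^\sigma
\]
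for all $\varrho>0$ and all $\varrho$-tubes $T\ni x$ and $T'\ni y$.
\end{theorem}

The cited corollary assumes that all tubes of some fixed width have small
mass, which follows here by compactness. It gives each of the two bounds on a
set of measure close to one, and $G$ is their intersection.

\begin{lemma}[Constructing a pair]\label{lem:pair}
Let $t,p,q>0$ and $s=\min\{t,p,1\}$. Suppose that for every small
$\epsilon>0$ there are a $(t-\epsilon)$-Frostman measure $\mu$ and a
$(p-\epsilon)$-Frostman measure $\nu$, compactly supported and vanishing on
lines, such that $\dH\Delta_x(\spt\mu)<q$ for all $x\in\spt\nu$. Then there
is a pair with $d(1)\le q$ and
\[
f(u)\ge tu,\qquad g(u)\ge pu,\qquad \Theta(u)\ge su,\qquad
H(\theta_u\mid y)\ge su.
\]
\end{lemma}

\begin{proof}
Fix $\epsilon$. After a similarity, restriction and normalization, $\nu$ and
$\mu$ are supported in the discs of radius $\frac1{10}$ about $(0,0)$ and
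$(1,0)$. Take $G$ from Theorem~\ref{thm:OSW} with exponent $s-2\epsilon$.

Let $N_0$ be large. For $x\in\spt\nu$, the compact set $\Delta_x(\spt\mu)$
lies in the interior of a finite union of closed dyadic intervals $I$ with
$|I|\le2^{-N_0}$ and $\sum|I|^q\le1$. The same intervals work for nearby
pins, so they can be chosen in a Borel manner. Let $G_N$ consist of the
$(x,y)\in G$ for which $|x-y|$ lies in a chosen interval of length $2^{-N}$.
Each pin has at most $2^{qN}$ such intervals. The sets $G_N$ cover $G$, so
for some $N\ge N_0$,
\[
(\nu\times\mu)(G_N)\ge N^{-2}(\nu\times\mu)(G).
\]
Choose $N_0$ so large that this measure is at least $2^{-\epsilon N}$, and
that $K$ and the Frostman constants are at most $2^{\epsilon N}$. Let
$(\tilde x,\tilde y)$ be distributed by the normalized restriction of
$\nu\times\mu$ to $G_N$. Round these points to $x,y\in2^{-N}\mathbb Z^2$.

Now let $\epsilon\to0$ along a sequence, with $N\to\infty$, and refine as in
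Section~\ref{sec:prelim}. The law of $(\tilde x,\tilde y)$ is still carried
by $G_N$, and its density with respect to $\nu\times\mu$ is at most
$\delta^{-o(1)}$. The Frostman bounds immediately give $f(u)\ge tu$ and
$g(u)\ge pu$. The Shannon mutual information of $\tilde x$ and $\tilde y$ is
at most the relative entropy of their law with respect to $\nu\times\mu$,
which is $o(N)$. In particular $I(x;y)=0$.

Let $\nu'(a)$ be the $\nu$-mass of the points rounded to $a$. By the tube
bound, the probability that $x=a$ and $\theta_u$ takes a given value is at
most $\nu'(a)\delta^{su-o(1)}$. By Gibbs' inequality, the expectation of
$-\log_2\nu'(x)$ is at least the Shannon entropy of $x$. Hence
$H(x,\theta_u)\ge H(x)+su$, that is, $\Theta(u)\ge su$. The bound for
$H(\theta_u\mid y)$ is symmetric.

Finally, given $\tilde x$, the variable $r_1$ has $O(2^{qN})$ possible
values. It is a function of $(x,y)$. Conditioning on $x$ in place of
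$\tilde x$ therefore raises its Shannon entropy by at most the mutual
information of $\tilde x$ and $\tilde y$. Thus $d(1)\le q$.
\end{proof}

We need one remark about lines. If an $s$-Frostman measure supported in $E$
gives positive mass to a line $\ell$, then $\dH(E\cap\ell)\ge s$. The
distance from any point $x$ is locally bi-Lipschitz on $\ell$ away from one
point. So in this case $\dH\Delta_xE\ge s$ for every $x$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose the theorem fails. By countable stability of dimension, there is
$q<Q(t,p)$ such that $\{x:\dH\Delta_xE<q\}$ has dimension greater than $p$.
For $0<\epsilon<t-q$, take a $(t-\epsilon)$-Frostman measure $\mu$ with
compact support $E'\subset E$. By the remark, $\mu$ vanishes on lines.

The set $\{x:\dH\Delta_xE'<q\}$ also has dimension greater than $p$. It is
Borel, because the condition that the compact set $\Delta_xE'$ has a finite
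open cover with $\sum|I|^{q'}<1/m$ is open in $x$. It therefore contains the
support of a Frostman measure $\nu$ of exponent greater than $p\ge1$. Such a
measure vanishes on lines. Lemma~\ref{lem:pair}, with $s=1$, now produces a
pair contradicting Proposition~\ref{prop:high}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:inside} and~\ref{thm:low}]
Suppose that $\sup_{x\in E}\dH\Delta_xE<q$, where $q$ is less than the
asserted bound. That bound is at most $t$. For small $\epsilon$, let
$\mu=\nu$ be a $(t-\epsilon)$-Frostman measure with compact support in $E$.
It vanishes on lines by the remark. Lemma~\ref{lem:pair}, with $p=t$,
produces a pair contradicting Proposition~\ref{prop:high} or
Proposition~\ref{prop:low}, respectively. The last assertion of
Theorem~\ref{thm:inside} is Theorem~\ref{thm:main} with $p=t_*$, since
$Q(t_*,t_*)=1$.
\end{proof}

\section{What is gained and what remains open}

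Most of the improvement does not depend on the precise Katz--Tardos exponent.
The three pairwise sums of a row of length three determine the row, so the
conclusion of Theorem~\ref{thm:KT} is elementary with $\alpha=\frac13$. All
the proofs remain valid for this value; the coefficient of $z$ in
Section~\ref{sec:high} is still negative. They then give the constant
$\frac{11}{13}$ in Theorem~\ref{thm:main} and the threshold $\frac65$ in
Theorem~\ref{thm:inside}.

These results fall short of the pinned conjecture in two ways. First, the
bound near dimension one is $0.8522\ldots$ and not $1$. With
$\eta=(1-\alpha)/(5-2\alpha)$ and $n=1$, the functions
\[
f(u)=g(u)=\min\{2u,1\},\qquad d(u)=\min\{u,1-\eta\},\qquad
\rho(u)=\min\{u,\eta\}
\]
give equality in \eqref{eq:gain} at $b=B$, in Lemma~\ref{lem:height} and in
\eqref{eq:key}. So these inequalities cannot be combined to give more. We do
not claim that any pair realizes these profiles. The functions $f$ and $g$
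describe $\delta^{-1}$ points spaced $\delta^{1/2}$ apart, which isolates the
following finite problem. Its analogue for exact distances is settled by
\cite{OAIpin}.

\begin{question}
Let $E\subset[0,1]^2$ be a $\delta^{1/2}$-separated set of about
$\delta^{-1}$ points. Must some $x\in E$ determine $\delta^{-1+o(1)}$
distances that are $\delta$-separated?
\end{question}

Second, the argument starts from a power loss in the number of distances, so
it detects dimension and not length. For positive length of a pinned distance
set, the threshold $\frac54$ of \cite{GIOW} is not improved here.

\begin{question}
If $\dH E>\frac65$, must $\Delta_xE$ have positive length for some $x\in E$?
\end{question}

\begin{thebibliography}{99}

\bibitem{BIY} W. Burstein, A. Iosevich and A. Yavicoli, \emph{Falconer's
conjecture through descent and chaining}, arXiv:2611.14867.

\bibitem{CC} P. Cholak, M. Cs\"ornyei, N. Lutz, P. Lutz, E. Mayordomo and
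D. M. Stull, \emph{Algorithmic information bounds for distances and
orthogonal projections}, preprint.

\bibitem{CSWZ} A. Cohen, P. Shmerkin, H. Wang and D. Zakharov,
\emph{Spread-out Furstenberg sets II: general configurations and fractal
restricted projections}, arXiv:2610.13682.

\bibitem{F} K. J. Falconer, \emph{On the Hausdorff dimensions of distance
sets}, Mathematika 32 (1985), 206--212.

\bibitem{FS} J. B. Fiedler and D. M. Stull, \emph{Dimension of pinned
distance sets for semi-regular sets}, arXiv:2309.11701.

\bibitem{GLW} S. Gan, B. Liu and S. Wu, \emph{Lebesgue measure of distance
sets and $L^2$ ball inflation}, arXiv:2610.05015.

\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou and H. Wang, \emph{On Falconer's
distance set problem in the plane}, Invent. Math. 219 (2020), 779--830.

\bibitem{H} E. Hrushovski, \emph{On pseudo-finite dimensions}, Notre Dame J.
Form. Log. 54 (2013), 463--495.

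\bibitem{ILLLR} K. Inami, J. Li, Y. Liang, B. Liu and F. Romero Acosta,
\emph{On the proof of Falconer distance conjecture}, arXiv:2611.13789.

\bibitem{IY} A. Iosevich and A. Yavicoli, \emph{Improved dimension bounds for
Falconer's distance problem in the plane}, arXiv:2610.05500.

\bibitem{KT} N. H. Katz and G. Tardos, \emph{A new entropy inequality for the
Erd\H os distance problem}, Contemp. Math. 342 (2004), 119--126.

\bibitem{KS} T. Keleti and P. Shmerkin, \emph{New bounds on the dimensions of
planar distance sets}, Geom. Funct. Anal. 29 (2019), 1886--1948.

\bibitem{Liu} B. Liu, \emph{Hausdorff dimension of pinned distance sets and
the $L^2$-method}, Proc. Amer. Math. Soc. 148 (2020), 333--341.

\bibitem{Liu26} B. Liu, \emph{Lebesgue measure of distance sets with regular
pins and multi-scale Mizohata--Takeuchi-type estimates}, preprint, 2026.

\bibitem{M} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean
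Spaces}, Cambridge University Press, 1995.

\bibitem{OAI} OpenAI, \emph{The Falconer distance conjecture in all
dimensions}, preprint, 2026, github.com/openai/math.

\bibitem{OAIpin} OpenAI, \emph{The weak pinned planar distance theorem},
preprint, 2026, github.com/openai/math.

\bibitem{OS} T. Orponen and P. Shmerkin, \emph{Projections, Furstenberg sets,
and the $ABC$ sum-product problem}, arXiv:2301.10199.

\bibitem{OSW} T. Orponen, P. Shmerkin and H. Wang, \emph{Kaufman and Falconer
estimates for radial projections and a continuum version of Beck's theorem},
Geom. Funct. Anal. 34 (2024), 164--201; numbering as in arXiv:2209.00348.

\bibitem{RW} K. Ren and H. Wang, \emph{Furstenberg sets estimate in the
plane}, arXiv:2308.08819.

\bibitem{SW} P. Shmerkin and H. Wang, \emph{On the distance sets spanned by
sets of dimension $d/2$ in $\R^d$}, arXiv:2112.09044.

\bibitem{ST} J. Solymosi and Cs. D. T\'oth, \emph{Distinct distances in the
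plane}, Discrete Comput. Geom. 25 (2001), 629--634.

\bibitem{S} D. M. Stull, \emph{Pinned distance sets using effective
dimension}, arXiv:2207.12501.

\end{thebibliography}

\end{document}
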